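# Strong geometrization in the Einstein flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a closed orientable three-manifold carry an expanding CMC vacuum Einstein flow whose curvature is $O(t^{-2})$ in Hubble time (type-III). With no further hypothesis, we prove that the manifold is aspherical, that the rescaled slices converge to the hyperbolic pieces of its geometric decomposition, and that the reduced volume decreases to the value determined by the Yamabe invariant. For type-III flows, this answers a question of Anderson and confirms conjectures of Fischer–Moncrief and Reiris.

## 1. Introduction

Our subject is the relation between the long-time geometry of an expanding vacuum spacetime and the topology of its slices. The standing hypotheses are these.

1. $M=[t_0,\infty)\times X$, where $X$ is a closed connected orientable three-manifold, and $g=-L^2dt^2+h(t)$ is a smooth Ricci-flat metric on $M$.
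2. The time-$t$ slice has constant mean curvature (CMC), with expansion $3/t$.
3. $|\mathrm{Rm}(g)|\le Ct^{-2}$, where the norm is taken with $L^2dt^2+h$.

Following Lott [L], we call this a *type-III Einstein flow*. Nothing is assumed about symmetry, diameter, topology or derivatives of the curvature.

Fischer and Moncrief [FM] showed that the reduced volume $t^{-3}\operatorname{vol}(X,h(t))$ is nonincreasing. Call its limit $V_\infty$. If the Yamabe invariant $\sigma(X)$ is nonpositive then $V_\infty\ge(-\sigma(X)/6)^{3/2}$, and they suggested that the flow attains this bound.

Under scale invariant curvature bounds, Anderson [A1] proved that subsequences of rescaled slices split along tori into hyperbolic pieces and collapsed graph manifolds. This *weak geometrization* says little about $X$, since even $S^3$ contains many hyperbolic link complements. Anderson asked whether the geometrization is *strong*, meaning that the tori are incompressible, and related the question to the recollapse conjecture.

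Reiris [R1] showed, under a $C^\alpha$ curvature bound, that the collapsed part loses its volume, and conjectured that the Thurston decomposition is the only possible limit. In [R2] he obtained this limit under Bel–Robinson bounds, provided that the reduced volume tends to its infimum. Lott [L] analyzed the collapsed part when $X$ is aspherical and the diameter is $O(t)$. For limits of dimension one or two, he also assumed the existence of auxiliary foliations.

### 1.1. Results

#### 1.1.1. Topology and volume

The first three theorems concern an arbitrary type-III Einstein flow.

**Theorem 1.1** (Subsection 5.2). *The manifold $X$ is aspherical.*

In particular, there is no type-III flow on $S^3$, on $S^1\times S^2$, or on a nontrivial connected sum.

**Theorem 1.2** (Proposition 3.2 and Subsection 5.2). *Let $H$ be the union of the hyperbolic pieces in the geometric decomposition of $X$. There are compact cores $H(t)$ exhausting $H$, and embeddings $f_t:H(t)\to X$ with incompressible boundary tori, such that $f_t^*(t^{-2}h(t))$ converges to the hyperbolic metric in $C^{1,\alpha}_{loc}$. The rescaled volume of $X-f_t(H(t))$ tends to zero.*

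**Theorem 1.3** (Subsection 5.2). *We have $V_\infty=\operatorname{vol}(H)=(-\sigma(X)/6)^{3/2}$.*

#### 1.1.2. Collapsed limits

The main step is the following rigidity theorem. It gives the conclusion of [L, Theorem 1.6] for every rescaling sequence, without the upper diameter bound or the auxiliary foliation.

**Theorem 1.4** (Proposition 4.3). *Suppose that $\liminf t^{-1}\operatorname{diam}(X,h(t))>0$. Then every pointed rescaling limit with a two dimensional orbit space is of Bianchi-III flat type. That is, it is locally the product of a line with the Lorentzian cone over a finite area hyperbolic orbifold.*

The curvature bound remains a hypothesis throughout, and we make no claim about flows that violate it.

#### 1.1.3. Method

Let $e^\phi$ be the length of a collapsed circle, or the area of a collapsed torus. We study timelike curves that maximize $\int e^\phi d\tau$. For circles these are geodesics of the conformal quotient metric used in [CM] and [L, Appendix A]. Unlike CMC foliations of that metric, maximizers always exist.

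Along them, the Raychaudhuri equation gives monotonic quantities. For tori, these force areas to grow strictly slower than $t^2$. For circles, they give the critical rate $t^2$, with dissipation. We follow the circle maximizers for all time, restarting a summable fraction of them, and show that the total dissipation is finite. This yields Theorem 1.4. The torus estimate then excludes the solid tori that could compress a cusp.

### 1.2. Comparison with Ricci flow

For Ricci flow, Hamilton [H] proved incompressibility from a first order differential inequality for the area of a minimal disk. The Einstein equations are of second order in time, and we do not know a useful analog of that inequality. We estimate the area of a meridian disk only inside a collapsed solid torus, after the rest of the thin part has been identified. As in [H], the hyperbolic pieces persist because of Mostow rigidity.

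### 1.3. Structure of the paper

Section 2 describes collapsed regions. Section 3 shows that the thin part decays. Sections 4 and 5 treat orbit spaces of dimension two and one, respectively. The monotonicity formulas are in Appendix A, which can be read after Section 2.

### 1.4. Conventions

Put $s=\log t$, $X_s=(X,t^{-2}h(t))$ and $G=t^{-2}(L^2dt^2+h)$. Unless indicated, distances and volumes refer to $X_s$ or $G$. Constants $c,C$ depend on the flow, and subscripts show other dependences. We write $\asymp$ for equality up to such constants.

## 2. Collapsed regions of a type-III flow

We first smooth the spacetime metric while keeping its Ricci tensor pointwise small. We then record what collapsing theory says about the slices. Finally, we make the shortest loop an exact symmetry of a nearby metric.

### 2.1. Smoothing

The type-III condition gives $c\le L\le1$. On balls in tangent spaces, it gives scale invariant $W^{1,p}$-bounds on the second fundamental form and $W^{2,p}$-bounds on $L$, in space and time; see [A1, Proposition 2.2] and [L, Section 2.3.1]. The lapse equation then bounds the spatial Hessian of $L$ pointwise. Hence $G$ has bounded curvature and $\nabla^2s$ is bounded in $C^{1/2}$.

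**Definition 2.1.** A Lorentzian metric $g'$ and a function $s'$ form an *admissible pair* if

- $(e^{-2s'}g',s',ds')$ is within a small fixed distance of $(e^{-2s}g,s,ds)$, and
- $e^{-2s'}\mathrm{Rm}(g')$ and $\nabla^{g'}ds'$ are bounded by a fixed constant.

Its *error* is $\operatorname{err}=|\mathrm{Ric}(g')|_G$.

**Lemma 2.2.** *For $\rho\in(0,\rho_0]$ there are a Riemannian metric $G_\rho$ and an admissible pair $(g_\rho,s_\rho)$, away from the initial slice, with $\operatorname{err}\le C\rho^{1/4}$. They tend to $(G,g,s)$ uniformly in $C^1$ as $\rho\to0$. The $j$-th derivatives of $\mathrm{Rm}(G_\rho)$, $e^{-2s_\rho}g_\rho$ and $ds_\rho$ are $O(\rho^{-j})$. The same holds if $\rho$ is a function whose logarithm has bounded derivatives of all orders with respect to $G_{\rho_0}$.*

*Proof.* Extend $G$ to $\mathbb R\times X$ as a product for very negative $s$. As in [BMR], let $G_\rho$ be its Ricci flow. Let $s_\rho$ solve the corresponding heat equation, starting from $s$. By [S], $|\nabla^j\mathrm{Rm}(G_\rho)|\le C_j\rho^{-j/2}$. In Uhlenbeck's gauge, $(\partial_\rho-\Delta)\nabla^2s_\rho=\mathrm{Rm}*\nabla^2s_\rho$. The $C^{1/2}$-bound therefore gives $|\nabla^{2+j}s_\rho|\le C_j\rho^{1/4-j/2}$ for $j\ge1$. Put
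$$g_\rho=e^{2s_\rho}\left(G_\rho-2|ds_\rho|^{-2}ds_\rho^2\right),$$
so that $g_0=g$.

Both $e^{-2s_\rho}\mathrm{Rm}(g_\rho)$ and $\mathrm{Ric}(g_\rho)$ are sums of two terms. One is linear in $(\mathrm{Rm}(G_\rho),\nabla^3s_\rho)$, with coefficients depending on $ds_\rho$. The other is a smooth function of $(ds_\rho,\nabla^2s_\rho)$. Applying $\partial_\rho-\Delta$ gives $O(\rho^{-3/4})$, the largest term being $\nabla^2s_\rho*\nabla^4s_\rho$. The curvature bounds follow from the maximum principle.

Relative to $e^{2s}G$, the tensors $\partial_\rho g_\rho$, $\nabla\partial_\rho g_\rho$ and $\partial_\rho^2g_\rho$ are $O(\rho^{-1/4})$, $O(\rho^{-3/4})$ and $O(\rho^{-5/4})$. This gives the $C^1$-convergence. It also shows that substituting a function for $\rho$ changes the curvature by $O(\rho^{1/4})$. ∎

### 2.2. Short loops

If $\liminf\operatorname{diam}(X_s)=0$ then $V_\infty=0$, and $X$ is almost flat, hence a flat or Nil manifold. Theorems 1.1–1.3 hold in that case. From now on we make the following assumption.

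**Assumption 2.3.** $\operatorname{diam}(X_s)\ge c$ for all $s$.

The *local cover* at $x\in X_s$ is a ball of fixed small radius in $T_xX$, with the pulled back metric. For a local deck transformation $Z$, let $\|Z\|$ be its largest displacement on the concentric ball of one tenth the radius. Let $\lambda$ be the least norm of a nontrivial $Z$, truncated at a small constant. Put
$$m=\operatorname{vol}(B(x,1))/\lambda .$$
Over a $G$-distance $D$, each of $\lambda$ and $m$ changes by a factor at most $e^{C(1+D)}$.

The next statement collects the three dimensional cases of results in [F], [CFG] and [L, Section 3.1]. Assumption 2.3 excludes three dimensional fibers, so the nilpotent structures are abelian.

**Proposition 2.4.**

1. *We have $c\lambda\le m\le C$. Where $\lambda\le cm$, the deck transformations of norm at most $cm$ are powers of a single $Z$, unique up to inversion.*
2. *Given $(x_i,s_i)$ with $s_i\to\infty$, a subsequence of the pointed rescaled flows converges, weakly in $W^{2,p}$ and in $C^{1,\alpha}$, to an Einstein flow on an étale groupoid. The limit exists for $t\in(0,\infty)$, has complete slices, and has local symmetry $\mathbb R^d$. Here $d=0$ if $\lambda\not\to0$, $d=1$ if $\lambda\to0$ and $m\not\to0$, and $d=2$ if $m\to0$. When $d=1$, large regions of $X_{s_i}$ are Seifert fibered over the limit orbifold.*
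3. *Where $m$ is small, $X_s$ is fibered by tori over a one-manifold. Over an endpoint lies a Klein bottle or a circle, called an axis. The fundamental group of the torus fibers has a reduced basis $Z_1,Z_2$ of norms $\asymp\lambda$ and $\asymp m$. Put $\|Z_1^jZ_2^{j'}\|=|j|\lambda+|j'|m$. In a limit, this is comparable to the $C^1$-norm of the corresponding Killing field.*

On an axis, the Killing field of the meridian $\mu$ rotates the normal plane through $2\pi$. Hence $\|\mu\|\ge c$ there.

### 2.3. Circle actions

**Lemma 2.5.** *There is $\omega\in(0,1)$ with the following property. On $\{\lambda\le cm\}$ there are a circle action, with generator $\xi$ defined up to sign, and an invariant admissible pair $(\bar g,\bar s)$ with $\operatorname{err}\le C\lambda^\omega$. The pair tends to $(g,s)$ in $C^1$ as $\lambda\to0$. Write $|\xi|_{\bar g}=e^\phi=e^{\bar s}\ell$. Then*
$$c\lambda m\le\ell\le C\lambda,\qquad \ell+|\nabla\xi|\asymp\lambda ,$$
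*and the area measure $dA=\ell^{-1}d\mathrm{vol}$ gives unit balls mass $\asymp m$.*

*Proof.* Apply Lemma 2.2 with a function $\rho\asymp\lambda^{4\omega}$. The orthonormal frame bundle of $G_\rho$ is parallelized by $\mathbb R^4\oplus\mathfrak{so}(4)$. Let $\Psi_B$ be the time-one flow of the constant field $B$. For each frame $e$ of the local cover, there is a unique $B(e)$ of size $\asymp\lambda$ with $\Psi_{B(e)}(e)=Ze$.

Since $Z$ commutes with all the flows, $B(\Psi_{B'}e)$ is a smooth function of $(e,B',B(e))$. This function vanishes when $B(e)=0$, and equals $B(e)$ when $B'$ is a multiple of $B(e)$. Thus $B$ is constant along its own flow lines, and its derivatives are $O(\lambda\rho^{-C_j})$.

The vector field $e\mapsto B(e)$ is equivariant under the structure group, so it descends to a field $\xi$ whose time-one flow is $Z$. On $M$ it generates a circle action. For small $\omega$, the action is $O(\lambda^{1/2})$-close to the identity in $C^3$ on local covers. Average $g_\rho$ and $s_\rho$ over the action to obtain $(\bar g,\bar s)$.

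Now $\xi$ is a Killing field for a metric of bounded curvature, and $\sup|\xi|\asymp\lambda$ on unit balls. Hence $\ell+|\nabla\xi|\asymp\lambda$. An orbit does not close up in the local cover, so $\ell\ge c\operatorname{inj}\ge c\lambda m$ by [CGT]. Where $\ell\ll\lambda$, the skew map $\nabla\xi/\lambda$ has rank two. So $\lambda/\ell$ has bounded average on unit balls, which gives the last claim. ∎

When using $(\bar g,\bar s)$ we drop the bars, and replace $\lambda$ and $m$ by their orbit averages. These changes affect the masses of unit balls only by bounded factors.

## 3. Decay of the thin part

In this section we apply Appendix A on time intervals of fixed length. The resulting estimates lose a constant factor, which strict decay can absorb. They identify the noncollapsed part, and show that circle fibers collapse at a definite rate.

### 3.1. Transport estimates

**Proposition 3.1.** *There is $C_0$ such that for each $T\ge1$ there are $D,\delta,\epsilon_1>0$ with the following properties. Let $S\subset X$, and let $N$ be its $D$-neighborhood in $X_s$.*

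1. *Suppose that $m\le\delta$ on $S$ at time $s+T$. Let $w=1/\max(\lambda,\epsilon)$ for a constant $\epsilon\ge0$. Alternatively, let $w=\|\mu\|/(\lambda m)$, where $\mu$ is a lattice element defined up to sign on $[s,s+T]\times N$. Then*
$$\int_Sw\,d\mathrm{vol}_{s+T}\le C_0e^{-T/4}\int_Nw\,d\mathrm{vol}_s .$$
2. *Suppose that $m\ge\delta$ and $\lambda\le\epsilon_1$ on $S$ at time $s+T$. Then*
$$\operatorname{vol}_{s+T}(S)\le C_0e^{-T/4}\operatorname{vol}_s(N),\qquad \int_S\lambda^{-1}d\mathrm{vol}_{s+T}\le C_0\int_N\lambda^{-1}d\mathrm{vol}_s .$$

*Proof.* Take $D=e^{CT}$ so large that $N$ contains, with room to spare, the time-$s$ causal past of the unit neighborhood of $\{s+T\}\times S$. In both parts we use maximizers with initial data $u_0=0$.

(1) For small $\delta$, the space is one dimensional at scale $10D$ near $S$. Coverings by $D$-balls then have bounded multiplicity, so we may assume that $S$ lies in one such ball. Suppose that the claim fails along a sequence $\delta_i\to0$. Pass to a limit of the pairs $(g_\rho,s_\rho)$, for a small fixed $\rho$.

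The limit has local $\mathbb R^2$-symmetry. After unfolding at Klein bottles, the quotient metric is $-L^2dt^2+h_{xx}dx^2$. Regard the lattices of the approximating flows as lattices of Killing fields. Let $R$ be the rescaled area of an orbit modulo the lattice, so that volume is $R$ times arclength.

We have $R\le C\lambda m$, and unit balls have volume $\lambda m$. Hence the *regular* points, where $R\ge c\lambda m$, occupy a definite length in each unit ball. We have $|Z|\le C\|Z\|$ everywhere, and $|Z|\asymp\|Z\|$ at regular points.

Suppose that $x=0$ is an axis. Then $RL$ vanishes there to first order, so it increases with $x$ on some interval $[0,x_1]$. By the $C^1$-convergence in Lemma 2.2, $x_1$ can be taken independent of $\rho$. Replacing $x(t)$ by $\max(x(t),x_1)$ increases the action of a curve that enters $x<x_1$. Thus maximizers ending at regular points stay a definite distance from the axes, independent of $\rho$. By (A.3) their boosts are bounded, so (A.6) holds if $\rho$ is small.

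The $w$-mass of a unit ball is comparable to $\min(m,\lambda m/\epsilon)$, or to $\|\mu\|$. Apply Lemma A.1 to the maximizer starting at $x$, as follows.

- For the second weight, take $Z=\mu$.
- For the first weight, if $\lambda(x)\ge\epsilon$, take for $Z$ both members of a reduced basis at $x$. At the endpoint, $m\le C(\|Z_1\|+\|Z_2\|)$.
- For the first weight, if $\lambda(x)<\epsilon$, take $\mathcal Q=\mathcal V$.

Integrate using (A.4) over the regular points in the unit spacetime neighborhood of $\{s+T\}\times S$. This gives the claimed inequality for large $i$, with a constant independent of $T$. That is a contradiction.

(2) For small $\epsilon_1$, Lemma 2.5 applies on the causal past in question. By (A.3) and the bounds on $\ell$, the boosts are at most $C_T/\delta$. So (A.6) holds if $\epsilon_1$ is small enough. Now integrate Lemma A.1 and (A.9), using (A.4). ∎

Except where indicated, we now fix $T$ with $C_0e^{-T/4}\le\frac18$, together with $D,\delta,\epsilon_1$.

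### 3.2. The noncollapsed part

Under stronger curvature hypotheses, the next result is due to Reiris [R1, R2].

**Proposition 3.2.** *There is a complete hyperbolic manifold $H$, possibly empty or disconnected, with $\operatorname{vol}(H)=V_\infty$ and the following properties. Each compact core of $H$ has embeddings in $X_s$ for large $s$. They are mutually isotopic, and the pulled back metrics converge in $C^{1,\alpha}$. For each $\epsilon>0$, the set $\{\lambda\ge\epsilon\}$ eventually lies in the image of a fixed core.*

*Proof.* Every limit with $d=0$ is the Lorentzian cone over a complete finite volume hyperbolic manifold; see [A1] and [L, Sections 2.3.3–2.3.4]. Along a subsequence of any $s_i\to\infty$, these limits form a finite disjoint union $H$.

For $\epsilon_2\le\epsilon_1$, put $U_s=\{\lambda\le\epsilon_2\}\subset X_s$. Split $U_{s+T}$ according to whether $m\le\delta$. Proposition 3.1, with $w=1$, gives
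$$\operatorname{vol}(U_{s+T})\le\tfrac14\operatorname{vol}(U_s)+\operatorname{vol}_s\{\epsilon_2\le\lambda\le C\epsilon_2\}.$$
For large $s$, the last set is approximated in a hyperbolic manifold of bounded volume. Such manifolds form a compact family on which volume is continuous [BP, Chapter E]. Hence $\lim_{\epsilon_2\to0}\limsup_s\operatorname{vol}(U_s)=0$, and every such $H$ has volume $V_\infty$.

By the Jørgensen–Thurston theorem, only finitely many $H$ have this volume. Since the limit flows are cones, $X_{s_i}$ and $X_{s_i+s'}$ have the same limit for $s'\in[0,1]$. Therefore $H$ is independent of the sequence. Almost isometric embeddings at nearby times are close, after composition with one of the finitely many isometries of $H$. So they can be chosen isotopic. ∎

### 3.3. The rate of collapse

**Proposition 3.3.**

1. *There is $\kappa>0$ such that if $\lambda(x_i,s_i)\to0$ and $\inf_im(x_i,s_i)>0$, then $\lambda(x_i,s_i)\le e^{-\kappa s_i}$ for large $i$.*
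2. *We have $\int_{X_s}\lambda^{-1}d\mathrm{vol}\le e^{o(s)}$.*

*Proof.* (1) Put $\epsilon(s)=2^{-(s-s_*)/T}$ and
$$I_{\epsilon_2}(s)=\int_{\{\lambda\le\epsilon_2\}}\frac{d\mathrm{vol}_s}{\max(\lambda,\epsilon(s))}.$$
At late times, the set where $\lambda\asymp\epsilon_2$ lies in the cusps of $H$. There $m\asymp\lambda$, and the integral of $\lambda^{-1}$ over this set is at most $C\epsilon_2$. If $\epsilon_2\ll\delta'$, a unit ball centered at a point with $\lambda\le C\epsilon_2$ and $m\ge\delta'$ lies in $\{\lambda\le\epsilon_2\}$. It contributes at least
$$c\,\delta'\min(1,\lambda/\epsilon(s))\tag{3.1}$$
to $I_{\epsilon_2}(s)$.

Consequently, there is $\eta_0>0$ such that $I_{\epsilon_2}(s)\le\eta_0$ forces $\lambda\le\epsilon(s)$ on the set $N$ of Proposition 3.1(2). The weight is then constant on that set. The two parts of Proposition 3.1 give
$$I_{\epsilon_2}(s+T)\le\tfrac12I_{\epsilon_2}(s)+C\epsilon_2.\tag{3.2}$$
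Choose $\epsilon_2$ small and $s_*$ large, so that $C\epsilon_2\le\eta_0/2$ and $I_{\epsilon_2}(s_*)=\operatorname{vol}(U_{s_*})\le\eta_0$. By induction, $I_{\epsilon_2}(s_*+nT)\le\eta_0$ for all $n$.

For any $\epsilon_3<\epsilon_2$, inequality (3.2) then eventually holds with $\epsilon_3$ in place of $\epsilon_2$. Thus $\limsup_nI_{\epsilon_3}(s_*+nT)\le2C\epsilon_3$. Taking $\epsilon_3\ll\inf m(x_i,s_i)$ and using (3.1), we get $\lambda(x_i,s_i)\le C\epsilon(s_i)$. Any $\kappa<(\log2)/T$ will do.

(2) Call the integral $\mathcal A(s)$, and let $T$ be arbitrary. The function $\lambda^{-1}$ is integrable on $H$. Hence Propositions 3.1 and 3.2 give $\mathcal A(s+T)\le2C_0\mathcal A(s)+C$ for large $s$. Since $C_0$ is independent of $T$, the claim follows. ∎

## 4. Two dimensional orbit space

The area estimate in Proposition 3.1(2) loses a constant at each step. To avoid this, we follow the same maximizers for all time. Their boosts could grow without bound, so at sparse times we discard those that have gone astray and start new ones. Subsection 4.1 shows that the cost is summable. Subsection 4.2 deduces Theorem 1.4.

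### 4.1. A maximizing congruence

Put $\Theta=\log(m^2/\lambda^\omega)$, $\kappa'=\omega\kappa/5$ and $\Omega_j=\{\Theta\ge j\kappa's\}$. For large $s$, Lemma 2.5 applies on $\Omega_1$, and we use its invariant pair there. Let $A_s$ denote area in the time-$s$ slice.

**Lemma 4.1.** *For large $s$, we have $A_s(\Omega_2-\Omega_3)\le e^{-cs}$.*

*Proof.* By Proposition 3.3(1), $m\le\delta$ on $\{\kappa's\le\Theta\le4\kappa's\}$ at late times. Starting from the unit neighborhood of $\Omega_2-\Omega_3$, we can apply Proposition 3.1(1), with $\epsilon=0$, about $cs$ times without leaving this set. Each application gains a factor $\frac18$. Now use Proposition 3.3(2). ∎

We inductively choose *restart times* $r_n\in[n^3,n^3+n^2]$ and data $u_n\ge0$ on those slices. Begin with a large $n_0$ and $u_{n_0}=0$. A constant $K$ will be fixed below, and all the data will be $C_K$-regular in the sense of Subsection A.1.

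Given $r_n$ and $u_n$, define $u$ by (A.2) on the unit neighborhood of $\Omega_3$, for $r_n<s\le(n+2)^3$. During this time, $\Theta$ changes by $o(s)$ along causal curves. Hence the maximizers lie in $\Omega_2$. By (A.3) and Lemma 2.5, their boosts satisfy $E\le e^{o(s)}/m$. Therefore
$$\operatorname{err}\cdot E^2\le e^{-\kappa's}.\tag{4.1}$$
For $s\ge r_n+1$ we also have
$$u\ge c\lambda t^2,\tag{4.2}$$
with $c$ independent of $K$. Indeed, one can reach any point by a timelike curve that spends a definite part of the last unit of time where $\ell\ge c\lambda$.

Call a point of $\Omega_3$, with $s\ge r_n+1$, *good* if it has a unique maximizer and
$$E\le K,\qquad \ell\ge\lambda/K,\qquad K^{-1}\le \frac{u}{e^\phi t}\le K.\tag{4.3}$$
Near a good point $x$, the derivatives $\nabla\phi$ and $\nabla^2\phi$ are bounded, so $e^{2\phi}g$ has bounded rescaled curvature. Consider the distance function in this metric from a slightly earlier point of the maximizer. After adding a constant, it touches $u$ from below at $x$. On a spacetime ball of radius depending only on $K$, its $C^2$-norm is at most $C_Ku(x)$.

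Once $r_{n+1}$ is chosen, we define $u_{n+1}$ by the following *envelope construction*. For each good $x$ in that slice, take a function
$$\underline u_x=\mathrm{const}-\Lambda\,u(x)\operatorname{dist}(\cdot,x')^2$$
on a small ball in the local cover, with the same $1$-jet at $x$ as $u$. If $\Lambda=\Lambda(K)$ is large, then $\underline u_x\le u$ on the ball and $\underline u_x<0$ on its boundary. Let $u_{n+1}$ be the supremum of $0$ and all the $\underline u_x$. It is invariant and $C_K$-regular. It is at most $u$, with equality at good points.

**Proposition 4.2.** *One can choose $K$ and the times $r_n$ so that $\int_s^{s+1}A_{s'}(\Omega_3)\,ds'$ is bounded and*
$$\sum_n\int_{r_n+1}^{r_{n+1}}\!\int_{\Omega_3}\Big(1_{\mathrm{not\ good}}+\min\big(1,\;t^2\dot\phi^2+t^2|F_\perp|^2\big)\Big)\,dA\,ds<\infty .\tag{4.4}$$
*Here $\dot\phi$ and $F_\perp$ are taken along the maximizers, as in Appendix A.*

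*Proof.* Call a maximizer *new* if it starts at a point that is not good. Any other maximizer continues one from the previous step, with the same value of $u$. Almost every such maximizer also continues the Jacobi fields, because the Hessians of two semiconvex functions agree almost everywhere on their coincidence set.

So, up to a null set, every maximizer is the final part of a geodesic that was new at some time $r_j$. By (4.1), Lemma A.2 applies to that entire geodesic. Let $\mathcal M_n$ be the sum, over $j\le n$, of the areas of the non-good parts of $\Omega_2$ at time $r_j$.

We claim that (4.3) holds at the calm times of Lemma A.2, when $s\ge r_n+1$. At such a time, (4.2) gives
$$c\lambda t^2\le u\le3\ell t\tau .$$
Since $\ell\le C\lambda$ and $\tau\le Ct$, we obtain $\ell\ge c\lambda$, $\tau\ge ct$ and $u\asymp e^\phi t$. By (A.3), the boost is at least $ce^{-CD'}E$ during the preceding time interval of length $D'$. Therefore
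$$\tau\le\max(\tau/10,\,Ce^{-D'}t)+Ce^{CD'}t/E .$$
For large $D'$, this bounds $E$. None of these constants depends on the regularity constant of the data. We may thus fix $K$ so that the claim holds.

By (A.4) and (A.10),
$$\int_{r_n+1}^{(n+2)^3}A_s(\Omega_3-\mathrm{good})\,ds\le C_K\mathcal M_n .$$
Choose $r_{n+1}$ in its interval so that the integrand is at most $C_K\mathcal M_n/n^2$. Lemma 4.1 then gives
$$\mathcal M_{n+1}\le(1+C_Kn^{-2})\mathcal M_n+e^{-cn^3}.$$
Hence $\mathcal M_n$ is bounded. Both assertions follow by integrating (A.9) and (A.10) over all new geodesics, recalling that $\tau\ge ct$ at calm times. ∎

### 4.2. Rigidity

**Proposition 4.3.** *Every limit flow with $d=1$ is of Bianchi-III flat type, over a finite area hyperbolic orbifold.*

*Proof.* Let $(x_i,s_i)$ be the basepoints. By Proposition 3.3(1), any ball of fixed radius around them eventually lies in $\Omega_3$. So the rescaled slices of the limit have area at most $C$, at all times.

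The construction of Subsection 4.1 works equally well with $r_n\in[n^3+2n^2,n^3+3n^2]$. For one of the two constructions, after passing to a subsequence, the distance from $s_i$ to the restart times tends to infinity. Use that one. Rescale so that $t=1$ at the basepoint, and divide $\xi$ by $\lambda(x_i,s_i)$. Write $u_i$ for the rescaled value function.

*Step 1: the limit of $u_i$.* By (4.4), good points at which $\dot\phi$ and $F_\perp$ tend to zero become dense. At these points $u_i$ has lower support functions with uniform bounds. Also, $u_i$ is monotone along causal curves. Hence a subsequence converges locally uniformly to a locally Lipschitz function $u\asymp e^\phi t$.

At every point, $u$ has a lower support function $\underline u$ with timelike gradient, such that
$$g(\nabla\underline u,\nabla\underline u)=-e^{2\phi},\qquad g(\nabla\underline u,\nabla\phi)=0,$$
and $F$ vanishes on the plane orthogonal to $\nabla\underline u$ and $\xi$. Thus $\nabla\phi$ is spacelike or zero, and $g(\nabla u,\nabla\phi)=0$ almost everywhere. By (A.1),
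$$\Box\phi=\tfrac14|F|^2\le0\tag{4.5}$$
weakly. Since $\ell\ge\lambda/K$, we also have $|\nabla\phi|\le C/t$.

*Step 2: transport of area.* After a bounded shift of $s_i$, we may assume that good points become dense in the slice $s=s_i$. Apply the envelope construction on this slice. The resulting value functions again converge to $u$.

Their maximizers therefore subconverge to curves along which $du=e^\phi d\tau$. By the equality case of the reversed Cauchy–Schwarz inequality, such a curve is almost everywhere tangent to $\nabla\underline u$. So $\phi$ is constant along it. Passing (A.9) to the limit, we obtain, for any compact interval $J$ and any $n\ge0$,
$$\int_n^{n+1}A_s\{\phi\in J\}\,ds\le C\,A_0\{\phi\in J\}.\tag{4.6}$$

*Step 3: $\xi$ is parallel.* Fix $\chi\ge0$ in $C_c^\infty(0,\infty)$. Let $\nu$ be the pushforward under $\phi$ of $\chi(u)|\nabla\phi|^2d\mathrm{vol}_g$. Multiply (4.5) by $\chi(u)\psi(\phi)$, where $\psi\ge0$ has compact support, and integrate by parts. Spatial cutoffs cause no error, because the area is finite and $\nabla\phi$ is bounded. Since $\nabla u$ is orthogonal to $\nabla\phi$, we get $\int\psi'\,d\nu\ge0$.

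Thus $\nu$ has a nonincreasing density. In particular, $\nu(J_n)$ is nondecreasing in $n$, where $J_n=[-n-1,-n]$. On the support of $\chi(u)$ we have $e^\phi t\asymp1$. There $s=-\phi+O(1)$ and $|\nabla\phi|^2d\mathrm{vol}_g\le C_\chi\,dA\,ds$. By (4.6),
$$\nu(J_n)\le C_\chi A_0\{\phi\in J_n\}\longrightarrow0 .$$
Hence $\nu=0$, and $\nabla\phi=0$. Then (4.5) gives $|F|^2=0$. As $F_\perp=0$, it follows that $F=0$. So $\xi$ is parallel, and the limit, being Ricci-flat, is flat.

*Step 4: the quotient is a cone.* The quotient is a flat three dimensional spacetime with complete CMC slices. These are smooth by elliptic regularity. Let $k^0$ be the traceless second fundamental form, $\mathcal K$ the Gauss curvature and $\mathsf A$ the unrescaled area. With respect to the unrescaled metric, the Gauss equation and the integrated lapse equation give
$$\int|k^0|^2=2\int\mathcal K+\frac92\frac{\mathsf A}{t^2},\qquad t\frac d{dt}\frac{\mathsf A}{t^2}=-\frac23\int L|k^0|^2 .$$
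The integral $\int\mathcal K$ is constant in time, since its derivative is the integral of the divergence of a bounded field on a complete orbifold of finite area. Thus
$$t\frac d{dt}\int|k^0|^2\le-c\int|k^0|^2 .$$
But $\int|k^0|^2\le C\mathsf A/t^2$ stays bounded as $t\to0$. Hence $k^0=0$. Then $L=\frac23$ and $\mathcal K=-9/(4t^2)$, which proves the proposition. ∎

## 5. One dimensional orbit space

What remains of $X$ is fibered by tori over intervals. The only topological danger is a solid torus. In this section we show that a solid torus can survive only as the neighborhood of a cone point of high order. We then prove the main theorems.

### 5.1. Solid tori

By Propositions 3.2 and 4.3, every limit with $d\le1$ is a *model*: the cone over a component of $H$, or a Bianchi-III flat flow. Over a hyperbolic two-orbifold, $m$ is comparable to the area of unit balls. The thick-thin decomposition therefore gives $\delta_0>0$ with the following property.

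$(*)$ For each $\eta>0$, at late times, any point with $m\ge\eta$ is joined to a point with $m\ge\delta_0$ by a path on which $m\ge c\min(\eta,\delta_0)$.

For small $\eta$, an *$\eta$-tube* is a solid torus $W\subset X_s$ on which $m\le C_1\eta$, and whose boundary is modelled on one of the following, with $W$ on the cusp side:

- the cross-section of diameter $\eta$ in a cusp of $H$;
- the preimage of a horocycle of length $\eta$ in a cusp of a Bianchi-III flat model.

We fix $C_1$ so large that the path in $(*)$ from a point with $m\ge C_1\eta$ cannot cross such a boundary. In the second case, let $p\ge0$ be the intersection number of the meridian $\mu$ with the circle fiber in $\partial W$.

**Proposition 5.1.** *There is $c_1>0$ such that for small $\eta$, at all sufficiently late times, there is no $\eta$-tube of the first kind, and every $\eta$-tube of the second kind has $p\ge c_1/\eta$.*

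*Proof.* Suppose that at a late time there is a tube of the first kind, or one with $p<c_1/\eta$.

*The tube persists.* During a unit of time, the rescaled model geometry changes by $o(1)$ near $\partial W$, apart from the circle fibers. So we can continue the boundary by a small isotopy, keeping its size equal to $\eta$. This preserves $\mu$ and $p$. By $(*)$, $\max_Wm$ cannot lie between $C_1\eta$ and $\delta_0$. It changes by a bounded factor in unit time, so it remains at most $C_1\eta$.

In the second case, we must check that the model at $\partial W$ is still a cusp. Take any limit there as $s\to\infty$. The boundary lies over an approximate horocycle of length $\eta$, which cuts off a region in the thin part of a finite area orbifold. Suppose that this region is compact. Since $W$ is a solid torus, the region is a disk with at most one cone point, of order $p\ge1$. The Gauss–Bonnet theorem gives $2\pi/p\le C\eta$, which is impossible for small $c_1$. So the region is a cusp. We obtain tubes $W_s$ for all later times.

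*The meridian is short at the boundary.* In the first case, the cusp tori have fixed isotopy classes. So $\mu$ is a fixed slope, and $\|\mu\|\le C\eta$ on $\partial W_s$.

In the second case, let $l(s)\asymp\|\mu\|$ be the length of the class $\mu$ in the almost flat torus $\partial W_s$. Its horizontal component has length about $p\eta$. In the model, a unit of time preserves rescaled horizontal lengths and multiplies vertical ones by $e^{-1}$. Hence
$$l(s+1)\le\tfrac12l(s)+Cp\eta .$$
In both cases, $\limsup\|\mu\|\le Cc_1$ on $\partial W_s$, once $\eta\le c_1$.

*The contradiction.* Put $\mathcal W(s)=\int_{W_s}\|\mu\|(\lambda m)^{-1}d\mathrm{vol}$. The $D$-neighborhood of $W_{s+T}$ in $X_s$ lies in the union of $W_s$ and a collar of bounded width. Proposition 3.1(1) gives
$$\mathcal W(s+T)\le\tfrac18\mathcal W(s)+C\sup_{\partial W_s}\|\mu\| .$$
So $\limsup\mathcal W\le Cc_1$. On the other hand, $\mathcal W\ge c$, because $\|\mu\|\ge c$ near the axis. These constants are independent of $\eta$, so this is absurd for small $c_1$. ∎

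**Proposition 5.2.** *If $\liminf_s\max_{X_s}m=0$, then $X$ is finitely covered by a torus bundle over a circle.*

*Proof.* By $(*)$, $\max m\to0$. So at late times, all of $X$ is described by Proposition 2.4(3). If there is no axis, the conclusion holds. Otherwise, after passing to a double cover if necessary, $X$ is a union of two solid tori. The meridian $\mu$ of one of them is then a lattice element on all of $X$. Proposition 3.1(1), with $S=X$, shows that $\int_X\|\mu\|(\lambda m)^{-1}d\mathrm{vol}\to0$. This contradicts the bound $\|\mu\|\ge c$ near the axis. ∎

### 5.2. Proofs of Theorems 1.1–1.3

Take $s_i\to\infty$. The total area in Proposition 4.2 is bounded, and each hyperbolic orbifold has a definite area. So, along a subsequence, the limits with $d=1$ form a finite union $O$ of finite area hyperbolic orbifolds. If both $H$ and $O$ are empty, Proposition 5.2 shows that $X$ is aspherical and has no hyperbolic piece.

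Otherwise, truncate the cusps of $H$ and $O$ at a small level $\eta$. For large $i$, the manifold $X$ is cut along tori into the cores of $H$, Seifert manifolds over the truncated components of $O$, and a remainder on which $m\le C_1\eta$. By Proposition 2.4(3), each component of the remainder is $T^2\times I$, a twisted $I$-bundle over the Klein bottle, or an $\eta$-tube.

By Proposition 5.1, each tube is attached to a Seifert piece and has $p\ge c_1/\eta$. The Seifert fibration extends over the tube, with a cone point of order $p$. This raises the orbifold Euler characteristic of the base by $1/p\le\eta/c_1$. The number of cusps of $O$ is fixed, so for small $\eta$ all the bases still have negative Euler characteristic.

Thus $X$ is assembled along tori from hyperbolic cores, Seifert manifolds with hyperbolic base orbifolds, and $I$-bundles over the torus or the Klein bottle. Each piece is aspherical and has $\pi_1$-injective boundary. Hence $X$ is aspherical and all the tori are incompressible. The complement of the hyperbolic cores is a graph manifold, so $H$ is the hyperbolic part of the geometric decomposition.

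With Proposition 3.2, this proves Theorems 1.1 and 1.2. For an aspherical three-manifold, Perelman's work gives $\sigma(X)=-6\operatorname{vol}(H)^{2/3}$; see [A2] and [KL, Section 93]. Theorem 1.3 follows. ∎

## Appendix A. Monotonicity formulas

In this appendix, $(g,s)$ is an admissible pair or a smooth limit of such pairs, and $t=e^s$. The pair is invariant under a local $\mathbb R^d$-action with $d\in\{1,2\}$, and we work where the orbits have dimension $d$. Norms are unrescaled.

### A.1. Maximizers

Let $e^\phi$ be the volume density of the orbits. Let $F$ be the curvature of their orthogonal distribution. Equation (A.8) of [L] gives
$$\Box\phi=\tfrac14|F|^2+O(\operatorname{err}\cdot t^{-2}).\tag{A.1}$$
Given an invariant function $u_0\ge0$ on the slice $t=t_1$, put
$$u(x)=\sup_\gamma\Big(u_0(\gamma(t_1))+\int_\gamma e^\phi\,d\tau\Big),\tag{A.2}$$
where $\gamma$ runs over causal curves from that slice to $x$.

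Call $u_0$ *$K$-regular* if, wherever $u_0>0$, we have $t|\nabla\phi|\le K$ and $u_0\le Ke^\phi t$, and $u_0$ is touched from below by a $C^2$-function $\underline u$ with $|\nabla\underline u|+t|\nabla^2\underline u|\le Ke^\phi$.

A maximizer is a timelike geodesic of $e^{2\phi}g$ with initial momentum $du_0$. Hence it is orthogonal to the orbits. Parametrize it by the proper time $\tau$ of $g$. Its *boost* is $E=-g(\dot\gamma,L^{-1}\partial_t)$, and initially $E\le C_K$. Since $\partial_t$ commutes with the Killing fields, $t\partial_t\phi$ is bounded. The geodesic equation gives
$$\Big|\frac d{ds}\log(e^\phi LE)\Big|\le C.\tag{A.3}$$

We use the standard facts of volume comparison; see [TG], and [M] for semiconvex potentials. At almost every starting point, $u_0$ is twice differentiable, and the maximizer has no focal point before its end. At a starting point, $u_0$ is also touched from above by a smooth function. So the endpoint map is countably Lipschitz, and the area formula applies. Let $\mathcal V$ be the Jacobian transverse to $\dot\gamma$, with $\mathcal V=E$ initially. For $f\ge0$ supported in the region covered by the maximizers,
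$$\int f\,d\mathrm{vol}_g\le\int\Big(\int_{\gamma_x}f\,\mathcal V\,d\tau\Big)d\mathrm{vol}_{h(t_1)}(x).\tag{A.4}$$

### A.2. The Raychaudhuri equation

Let $k$ be the second fundamental form of the level sets of $u$. Put $\theta=\operatorname{tr}k=\dot{\mathcal V}/\mathcal V$ and $Y=\theta+\dot\phi$. The acceleration of the congruence is $-(\nabla\phi+\dot\phi\dot\gamma)$, with divergence $-\Box\phi-\ddot\phi-\theta\dot\phi$. Hence
$$\dot Y=-|k|^2-\theta\dot\phi-\Box\phi-\mathrm{Ric}(\dot\gamma,\dot\gamma).$$

Split $k$ into the block $k_\parallel$ along the orbits, the orthogonal block $k_\perp$, and the mixed block. Then $\operatorname{tr}k_\parallel=\dot\phi$, and the mixed block is $\frac12F(\dot\gamma,\cdot)$. Also $|F|^2=|F_\perp|^2-2|F(\dot\gamma,\cdot)|^2$, where $F_\perp$ is the restriction of $F$ to $\dot\gamma^\perp$. By (A.1), the mixed terms cancel:
$$\dot Y=-|k_\perp|^2-|k_\parallel|^2-\theta\dot\phi-\tfrac14|F_\perp|^2+O(\operatorname{err}\cdot E^2t^{-2}).\tag{A.5}$$
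We assume that, along the geodesic,
$$\operatorname{err}\cdot E^2\le c,\qquad\int\operatorname{err}\cdot E^2\,ds\le1.\tag{A.6}$$

Initially $Y\le C_K/t_1$. Start the proper time at $\tau_1=c_Kt_1$, so that $\tau Y\le2$ initially. Note that $\tau\le Ct$. Put
$$z=\tau Y,\qquad y=3-z,\qquad a=\tau\dot\phi,\qquad\beta=\tfrac14\tau^2|F_\perp|^2 ,$$
and let a prime denote the derivative in $\varsigma=\log\tau$. When $d=2$, choose a Killing field $Z$ and put $b=(\log|Z|)'-a/2$. Then $\tau^2|k_\parallel|^2\ge a^2/2+2b^2$.

We have $(\log\mathcal V)'=z-a$ and $\tau\operatorname{tr}k_\perp=z-2a$. Up to an error $O(\operatorname{err}\cdot E^2\tau^2/t^2)$, equation (A.5) gives
$$z'\le\begin{cases}z-\frac12z^2+za-2a^2-\beta,&d=1,\\[2pt] z-z^2+3za-\frac72a^2-2b^2,&d=2.\end{cases}\tag{A.7}$$
Both right-hand sides are less than $-0.1$ when $z=2.9$. So $y\ge0.1$ throughout.

### A.3. Monotonic quantities

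For a positive quantity $\mathcal Q$ and an exponent $q$,
$$y\Big(\log\frac{\mathcal Q}{\tau^qy}\Big)'=y\big((\log\mathcal Q)'-q\big)+z'.\tag{A.8}$$
Insert (A.7). Apart from the error term, the right-hand side is bounded above as in the table. In the first three rows we have maximized over $a$ and $b$.

| $d$ | $\mathcal Q$ | $q$ | upper bound |
|---|---|---|---|
| 2 | $\mathcal Ve^{-\phi}\lvert Z\rvert$ | $7/4$ | $-\frac1{28}(12z^2-59z+75)$ |
| 2 | $\mathcal V$ | $5/2$ | $-\frac1{14}(12z^2-67z+96)$ |
| 1 | $\mathcal V$ | $5/2$ | $-(z^2-5z+\frac{51}8)$ |
| 1 | $\mathcal Ve^{-\phi}$ | $2$ | $-\frac32(z-2)^2+3a(z-2)-2a^2-\beta$ |

Let $\mathcal Q_1$ be the initial value of $\mathcal Q$.

**Lemma A.1.** *In the first three cases, $\int\mathcal Q\,t^{-q-1}d\tau\le C_K\mathcal Q_1t_1^{-q}$.*

*Proof.* The three quadratics have negative discriminants. So, including the error, the right-hand side of (A.8) is at most $-cy^2$. Thus $(\mathcal Q/(\tau^qy))'\le-c\,\mathcal Q/\tau^q$. Integrate, and use $\tau\le Ct$. ∎

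In the last case, the measure $\mathcal Qt^{-3}d\tau$ corresponds to $dA\,ds$ under (A.4).

**Lemma A.2.** *Let $d=1$ and $\mathcal Q=\mathcal Ve^{-\phi}$. On any $s$-interval of length one,*
$$\int\mathcal Q\,t^{-3}d\tau\le C_K\mathcal Q_1t_1^{-2}.\tag{A.9}$$
*There is a set of times, called calm, at which $u\le3e^\phi\tau$ and $\tau\ge10\tau_1$, such that over the whole geodesic,*
$$\int\Big(1_{\mathrm{not\ calm}}+\min(1,a^2+\beta)\Big)\mathcal Q\,t^{-3}d\tau\le C_K\mathcal Q_1t_1^{-2}.\tag{A.10}$$

*Proof.* Put
$$\mathcal D=\frac{(z-2)^2+a^2+\beta}{5y}.$$
The last entry of the table is at most $-y\mathcal D$. By (A.6), the error term has bounded integral in $\varsigma$. So there is a function $\mathcal L\asymp\mathcal Q/(\tau^2y)$ with $\mathcal L'\le-\mathcal D\mathcal L$. In particular, $\mathcal L$ is nonincreasing and $\int\mathcal D\mathcal L\,d\varsigma\le\mathcal L_1\le C_K\mathcal Q_1t_1^{-2}$.

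Since $y\le1+|z-2|$, we have
$$|a|,\ |z-2|\le\tfrac14+25\mathcal D,\qquad y\min(1,a^2+\beta)\le C\mathcal D .$$
Also,
$$\mathcal Qt^{-3}d\tau\asymp\mathcal L\,y\,(\tau/t)^3d\varsigma\le C\mathcal L(1+\mathcal D)(\tau/t)^3d\varsigma .$$
On a unit $s$-interval, $\int(\tau/t)^3d\varsigma\le C$. This proves (A.9), and bounds the second term in (A.10).

Call $\varsigma$ calm if $\varsigma\ge\varsigma_1+\Lambda_K$, for a large constant $\Lambda_K$, and
$$\int_{\tilde\varsigma}^{\varsigma}\mathcal D\le\frac{\varsigma-\tilde\varsigma}{100}\qquad\text{for all }\tilde\varsigma\in[\varsigma_1,\varsigma].$$
At a calm time, $|\phi(\varsigma)-\phi(\tilde\varsigma)|\le\frac12(\varsigma-\tilde\varsigma)$. Therefore
$$u=u_0+\int e^\phi\tau\,d\varsigma\le\big(C_Ke^{-\Lambda_K/2}+2\big)e^\phi\tau\le3e^\phi\tau .$$

By the rising sun lemma, the times at which the integral condition fails form disjoint intervals. On every initial segment of such an interval, the average of $\mathcal D$ is at least $\frac1{100}$. Since $\mathcal L$ is nonincreasing, it follows that
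$$\int_{\mathrm{not\ calm}}\mathcal L\,d\varsigma\le\Lambda_K\mathcal L_1+100\int\mathcal D\mathcal L\,d\varsigma .$$
This bounds the first term in (A.10). ∎
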